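\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{{\bf C}}
\newcommand{\RR}{{\bf R}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\Af}{{\bf A}_f}
\newcommand{\HH}{\mathcal H}
\newcommand{\lieg}{\mathfrak g}
\newcommand{\liek}{\mathfrak k}
\newcommand{\liel}{\mathfrak l}
\newcommand{\liep}{\mathfrak p}
\newcommand{\lieq}{\mathfrak q}
\newcommand{\lieu}{\mathfrak u}
\newcommand{\su}{\mathfrak{su}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{On the Archimedean Components of\\Galois Conjugate Automorphic Representations}
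\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that characteristic classes act rationally on the square integrable harmonic forms on an arithmetic quotient, and that for $\su(p,q)$ the resulting modules separate the Levi factors in the Vogan-Zuckerman classification. It follows that Galois conjugation of the cohomological discrete spectrum leaves the non-compact part of the Levi factor unchanged at each real place where the group is unitary. This holds with multiplicities, in every weight, and for every automorphism of $\CC$. As an application we prove relations between different archimedean places which are predicted by Arthur's conjectures.
\end{abstract}

\tableofcontents

\section*{Introduction}

In \cite{clozel1990} Clozel attached to each regular algebraic cuspidal representation of $\GL(n)$ and each $\sigma\in\Aut(\CC)$ a conjugate cuspidal representation, and he determined its archimedean component. Here we take up the archimedean half of this problem for arbitrary forms of the unitary groups, in arbitrary weight, and for the entire discrete spectrum.

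Let $G$ be a reductive group over $\QQ$, and let $\pi_\infty\otimes\pi_f$ be a discrete automorphic representation which has cohomology with coefficients in an algebraic representation $E$. The rational structure on cohomology produces a discrete automorphic representation with finite part ${}^\sigma\pi_f$ and coefficients ${}^\sigma E$. One would like to know what its archimedean component is. If $E$ has regular highest weight, it is tempered. Otherwise many modules $A_\lieq(\lambda)$ share the infinitesimal character in question, and Betti numbers do not distinguish them. For $\su(2,2)$, the module with Levi factor $\mathfrak s(\lieu(1,1)\oplus\lieu(1,1))$ has the Poincar\'e polynomial
\begin{equation}
t^2+2t^4+t^6\;=\;(t^2+t^4+t^6)+t^4,
\label{eq:intro}
\end{equation}
and the right hand side belongs to the sum of a module with Levi factor $\mathfrak s(\lieu(2,1)\oplus\lieu(0,1))$ and a discrete series representation. So it is not even evident that the conjugate of a discrete series representation may be taken in the discrete series.

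Franke \cite{franke} extended Clozel's results to the full cohomology of $\GL(n)$, and Grobner and Raghuram \cite{grobnerraghuram} studied its inner forms. Rationality questions for general groups are discussed in \cite{januszewski}. For groups with Shimura varieties, Blasius, Harris and Ramakrishnan \cite{bhr} conjugate cusp forms by means of coherent cohomology. That method remains on the given Shimura variety only if $\sigma$ fixes the reflex field. For quasi-split unitary groups one may turn to Mok's classification \cite{mok}, which is extended in \cite{kmsw} to generic parameters on pure inner forms. To our knowledge there is no such classification of the non-tempered spectrum for all forms and isogeny types, and there is none for non-congruence subgroups.

In a simple factor $\lieg_v=\su(p_v,q_v)$ of the real Lie algebra, the Levi factor of a $\theta$-stable parabolic subalgebra $\lieq$ has the shape
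\begin{equation}
\liel_v\;=\;\mathfrak s\big(\lieu(a_1,b_1)\oplus\cdots\oplus\lieu(a_s,b_s)\big).
\label{eq:levi}
\end{equation}
We let $T_v$ be the multiset of those pairs $(a_i,b_i)$ with $a_ib_i\neq0$, and call $T=(T_v)_v$ the {\em type} of $A_\lieq(\lambda)$. The discrete series is characterized by the empty type. We write $m_T(\pi_f,E)$ for the sum of the multiplicities of $\rho\otimes\pi_f$ in the discrete spectrum, where $\rho$ runs through the representations of $G(\RR)^0$ of type $T$ which have cohomology with coefficients in $E$. Our main result is the following (Corollary \ref{cor:main} in the text).

\begin{introtheorem}
Let $G$ be a connected reductive group over $\QQ$ whose center has the same split rank over $\QQ$ and over $\RR$. Assume that each non-compact simple factor of its real Lie algebra is of the form $\su(p,q)$. Then for all $E$, $\pi_f$, $T$ and all $\sigma\in\Aut(\CC)$,
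$$
m_T({}^\sigma\pi_f,{}^\sigma E)\;=\;m_T(\pi_f,E).
$$
In particular, if $\pi_f$ is the finite part of a cohomological cuspidal representation which lies in the discrete series at infinity, then so is ${}^\sigma\pi_f$, for the same group $G$.
\end{introtheorem}

This covers special unitary groups, unitary groups and groups of rational unitary similitudes over CM fields, including those attached to division algebras. Theorem \ref{thm:main} is more general: It allows arbitrary further factors at infinity, and it applies to non-congruence subgroups.

The automorphism $\sigma$ permutes the components of the weight among the archimedean places, but by Theorem A it does {\em not} move the components of the type. Hence the Levi factor at one place constrains the weight at all the others (Theorem \ref{thm:weights}).

\begin{introtheorem}
Assume in addition that $G^{\rm ad}$ is $\QQ$-simple. If a representation of type $T$ contributes to the discrete spectrum with coefficients in $E$, then for any two archimedean places $v$ and $w$ the highest weight of $E$ at $w$ contains disjoint constant strings of the lengths $a+b$, $(a,b)\in T_v$.
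\end{introtheorem}

The local theory gives this for $v=w$ only. As a result the vanishing range of Vogan and Zuckerman improves, even for weights which are singular at every place (Corollary \ref{cor:vanishing}). For compact Shimura varieties we prove furthermore that $m_T(\pi_f,E)$ does not change when the components of $T$ are permuted by the Galois group of the reflex field (Theorem \ref{thm:places}). Both statements reflect the expectation that the $\mathrm{SL}(2)$ in an Arthur parameter is the same at all places \cite{arthur,clozel2007}.

Our proof does not use the trace formula. We regard cohomology as a module over the characteristic classes of the maximal compact subgroups of the individual real factors. These classes are topological, so $\sigma$ fixes them place by place. The module attached to $A_\lieq(\lambda)$ is the cohomology of a product of Grassmannians, and its annihilator encodes a product of rectangular Schur functions. Unique factorization then recovers the type. These modules are decomposable in general, and we do not claim that $\sigma$ respects the subspace spanned by the classes of a given type. We show instead that the modules are linearly independent, which suffices for comparing multiplicities.

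The action of the cohomology of the compact dual was used by Venkataramana \cite{venkataramana} and, in terms of Young diagrams, by Bergeron \cite{bergeron} in the study of restriction maps. Bergeron, Millson and M\oe glin \cite{bmm} obtain rationality results for the special part of the cohomology of unitary Shimura varieties in low degree. For non-compact quotients we rely on the weighted cohomology of Goresky, Harder and MacPherson \cite{ghm}, on Nair's comparison theorem \cite{nair}, and on the extension of homogeneous bundles to the boundary due to Goresky and Tai \cite{goreskytai} and Zucker \cite{zucker}.

We do not solve the problem for the other real forms. For $\mathfrak{sp}(2n,\RR)$, $\mathfrak{so}^*(2n)$ and $\mathfrak{sp}(p,q)$ we only obtain a weaker statement, which is Proposition \ref{prop:coxeter}.

The first two sections are valid for all real forms and establish the rationality of the action of characteristic classes. The third section contains the local theory. In the fourth section we prove Theorem A, and the last section compares different places.

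\section*{Notation}

Throughout, $G$ is a connected reductive group over $\QQ$ whose center $Z$ has the same split rank over $\QQ$ and over $\RR$. For instance $G$ may be any semisimple group. The assumption implies that each neat arithmetic subgroup lies in the derived group. A superscript $0$ indicates the identity component, $G(\QQ)^0:=G(\QQ)\cap G(\RR)^0$, and $\Af$ is the ring of finite adeles.

We put $G_0:=G^{\rm ad}(\RR)^0$, fix a maximal compact subgroup $K\subseteq G_0$, and set $D:=G_0/K$. The simple factors of the real Lie algebra of $G_0$ are denoted by $\lieg_v$, and $\lieg=\liek\oplus\liep$ is the complexified Cartan decomposition. We let $\mathcal U$ be the set of those $v$ for which $\lieg_v$ is isomorphic to some $\su(p_v,q_v)$ with $p_vq_v\neq0$. We fix such isomorphisms, compatible with the Cartan involutions.

By $E$ we denote an irreducible algebraic representation of $G_\CC$. For $\sigma\in\Aut(\CC)$ and a representation $V$ of $G(\QQ)$ or of $G(\Af)$ we set ${}^\sigma V:=V\otimes_{\CC,\sigma}\CC$. Then ${}^\sigma E$ is again algebraic.

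We write $\Pi(E)$ for the finite set of irreducible representations $\rho$ of $G(\RR)^0$ which are unitary on the derived group, on which $Z(\RR)^0$ acts as on $E^\vee$, and for which
$$
H^\bullet(\rho)\;:=\;H^\bullet(\lieg,\liek;\rho\otimes E)\;\neq\;0.
$$
For such $\rho$ the standard complex has zero differential, so $H^\bullet(\rho)=\Hom_\liek(\bigwedge^\bullet\liep\otimes E^\vee,\rho)$. We let $m(\rho\otimes\pi_f)$ be the multiplicity of $\rho\otimes\pi_f$ in the discrete automorphic spectrum, considered as a representation of $G(\RR)^0\times G(\Af)$.

The Poincar\'e polynomial of a finite-dimensional graded complex vector space $M$ is $P(M):=\sum_j\dim M^j\cdot t^j$.

\section{Harmonic forms}

In this section we recall weighted cohomology and use it to put a rational structure on square integrable harmonic forms. We fix a neat arithmetic subgroup $\Gamma\subseteq G(\QQ)^0$, which need not be a congruence subgroup. Then $X:=\Gamma\backslash D$ is a complete oriented Riemannian manifold, and we let $\widehat X$ be its reductive Borel-Serre compactification. If $X$ is compact, the results of this section and the next reduce to Hodge theory and Chern-Weil theory.

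\subsection{Square integrable forms}

Let $\HH^\bullet(\Gamma,E)$ be the space of square integrable harmonic forms on $X$ with values in the local system of $E$, for an admissible metric. By Borel and Garland \cite{borelgarland} it is finite-dimensional and equals the relative Lie algebra cohomology of the discrete spectrum. For semisimple $G$ this reads
\begin{equation}
\HH^\bullet(\Gamma,E)\;=\;\bigoplus_{\rho\in\Pi(E)}H^\bullet(\rho)^{\oplus m(\rho,\Gamma)},
\label{eq:matsushima}
\end{equation}
where $m(\rho,\Gamma)$ is the multiplicity of $\rho$ in the discrete part of $L^2(\Gamma\backslash G(\RR)^0)$.

Let $r$ be the distance from a base point of $X$. We denote by $L^\bullet(E)$ the complex of measurable $E$-valued forms $\alpha$ for which $(1+r)^j\alpha$ and $(1+r)^jd\alpha$ are square integrable for all $j\geq0$. This is the complex $L^\bullet_{\lambda-\log}$ of \cite{nair} for $\lambda=0$. Imposing the same conditions locally on $\widehat X$ we obtain a complex of sheaves $\mathcal L^\bullet(E)$ with global sections $L^\bullet(E)$.

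The exponents of a square integrable automorphic form satisfy the strict inequalities in Langlands' criterion (cf.\ \cite{langlands} and \cite[I.4.1, I.4.11]{mw}). Such a form therefore stays square integrable after multiplication by $e^{\varepsilon r}$ for small $\varepsilon>0$. Hence
\begin{equation}
\HH^\bullet(\Gamma,E)\;\subseteq\;L^\bullet(E).
\label{eq:decay}
\end{equation}

\subsection{Weighted cohomology}

The upper and lower middle weight profiles $\mu$ and $\nu$ give rise to complexes of fine sheaves $W^\mu C^\bullet(E)\subseteq W^\nu C^\bullet(E)$ on $\widehat X$, which consist of differential forms on $X$. We write $W^\mu H^\bullet(E)$ and $W^\nu H^\bullet(E)$ for their cohomology. We need the following results.
\begin{itemize}
\item[(W1)] Integration of exterior products is a perfect pairing between $W^\nu H^\bullet(E)$ and $W^\mu H^\bullet(E^\vee)$ (Poincar\'e duality, \cite{ghm}).
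\item[(W2)] If $U$ is a representation of $G$ over $\QQ$, both complexes for $U_\CC$ and the map between them come, in the derived category, from complexes of sheaves of $\QQ$-vector spaces. These rational structures are natural in $U$ and for the coverings $\Gamma'\backslash D\to\Gamma\backslash D$ given by elements of $G(\QQ)^0$ (\cite[Part IV]{ghm}).
\item[(W3)] We have an inclusion $W^\mu C^\bullet(E)\subseteq\mathcal L^\bullet(E)$, and it induces an isomorphism of $W^\mu H^\bullet(E)$ with the cohomology of $L^\bullet(E)$ (\cite[Theorem A and \S2]{nair}).
\end{itemize}

\subsection{The Galois action}

In the equal rank case the next proposition is contained in \cite[Corollary B]{nair}. The general case is anticipated in the introduction of \cite{saper}.

\begin{proposition}\label{prop:projection}
Orthogonal projection to harmonic forms induces a surjection
$$
h:\quad W^\mu H^\bullet(E)\;\to\;\HH^\bullet(\Gamma,E),
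$$
whose kernel is the kernel of $W^\mu H^\bullet(E)\to W^\nu H^\bullet(E)$.
\end{proposition}

\begin{proof}
Let $B$ be the $L^2$-closure of the space of differentials of compactly supported smooth forms. For a closed square integrable form $\alpha$ we have $\alpha-h(\alpha)\in B$. Since $X$ is complete, $B$ contains the coboundaries of $L^\bullet(E)$. Thus $h$ is well defined, and it is surjective by (W3) and \eqref{eq:decay}.

Elements of $B$ pair to zero with closed square integrable forms. For cocycles $\alpha\in L^\bullet(E)$ and $\beta\in L^\bullet(E^\vee)$ we therefore get
$$
\int_X\alpha\wedge\beta\;=\;\int_Xh(\alpha)\wedge h(\beta).
$$
The Hodge star shows that the pairing of harmonic forms is perfect. So $h(\alpha)=0$ if and only if $\alpha$ pairs to zero with all of $W^\mu H^\bullet(E^\vee)$. By (W1) this means that $\alpha$ vanishes in $W^\nu H^\bullet(E)$.
\end{proof}

By (W2) and Proposition \ref{prop:projection}, the space $\HH^\bullet(\Gamma,U_\CC)$ has a natural $\QQ$-structure, and hence a semilinear action of $\Aut(\CC)$. Any $E$ is the image of an idempotent $e\in\End_G(U)\otimes\CC$ for a suitable $U$, and then ${}^\sigma E$ is the image of $\sigma(e)$. By restriction we obtain a $\sigma$-linear bijection
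\begin{equation}
\sigma:\quad\HH^\bullet(\Gamma,E)\;\to\;\HH^\bullet(\Gamma,{}^\sigma E).
\label{eq:sigma}
\end{equation}
It preserves degrees and commutes with pullback along the coverings in (W2).

\section{Characteristic classes}

Let $R:=H^\bullet(BK,\QQ)$. The invariant connection on the principal bundle $G_0\to D$ attaches to each $c\in R$ an invariant closed form $\Omega_c$ on $D$. Exterior multiplication by $\Omega_c$ turns each $H^\bullet(\rho)$, and hence $\HH^\bullet(\Gamma,E)$, into a graded $R$-module. In this section we prove

\begin{theorem}\label{thm:rational}
The map \eqref{eq:sigma} commutes with the action of $R$.
\end{theorem}

The difficulty is that $\HH^\bullet(\Gamma,E)$ need not inject into the cohomology of $X$. So we have to identify multiplication by $\Omega_c$ with the cup product by a rational class on $\widehat X$. We call a tensor on $X$ {\em bounded} if its pointwise norm is bounded.

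\subsection{Adapted sections}

The following construction underlies the extension of homogeneous bundles to $\widehat X$ in \cite{goreskytai,zucker}. We spell it out because we need an estimate.

For a rational parabolic subgroup $P$ let $N_PA_PM_P$ be the Langlands decomposition of the corresponding subgroup of $G_0$ with respect to $K$. It provides coordinates
$$
(n,a,z)\;\in\;N_P\times A_P\times D_P\;=\;D,\qquad D_P:=M_P/(K\cap M_P).
$$
A point in the stratum of $P$ has a basis of neighborhoods $V\subseteq\widehat X$ with
\begin{equation}
V\cap X\;=\;\big((\Gamma\cap N_P)\backslash N_P\big)\times A_P(t)\times O.
\label{eq:neighborhood}
\end{equation}
Here $O\subseteq D_P$ is a small ball, and $A_P(t)$ is defined by $a^\alpha>t$ for all simple roots $\alpha$ (cf.\ \cite[1.3]{nair}). The functions $z$ and $a^{-\alpha}$ extend continuously to $V$. We allow $P=G$.

The geodesic action of $A_P$ on $D$ lifts to $G_0$ by
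$$
a\bullet(na'mk)\;:=\;naa'mk,\qquad n\in N_P,\;a'\in A_P,\;m\in M_P,\;k\in K.
$$
Equivalently $a\bullet g=a_gg$, where $a_g$ is the lift of $a$ to the Levi subgroup of $P$ which is stable under the Cartan involution at $gK$. We call a smooth section of $G_0\to D$ over a set $N_P\times A_P\times O'$, with $O'$ open, {\em $P$-adapted} if it is equivariant for this action and for left translation by $N_P$. The second description shows that an element $\gamma\in\Gamma$ carries $P$-adapted sections to $\gamma P\gamma^{-1}$-adapted ones. It also shows that a $P$-adapted section is $Q$-adapted for all $Q\supseteq P$.

For $V$ as in \eqref{eq:neighborhood} we choose a smooth section $s$ of $M_P\to D_P$ near the closure of $O$ and set
$$
u_V(n,a,z)\;:=\;n\,a\,s(z).
$$
This is $P$-adapted, and it descends to a section of $\Gamma\backslash G_0\to X$ over $V\cap X$.

\begin{lemma}\label{lem:frames}
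The connection form of $u_V$ is bounded. The transition function $u_V^{-1}u_{V'}$ extends to a continuous map $V\cap V'\to K$.
\end{lemma}

\begin{proof}
We have
$$
u_V^{-1}du_V\;=\;\mathrm{Ad}(as)^{-1}(n^{-1}dn)\;+\;a^{-1}da\;+\;s^{-1}ds.
$$
The connection form is the $\liek$-component of this expression, and the metric is the norm of its $\liep$-component. The $\liep$-components of the three summands are orthogonal to each other. The first summand takes values in the Lie algebra of $N_P$, where both components have the same norm. The second has no $\liek$-component. For the third we use that $O$ is relatively compact. This proves the first claim.

Let $y\in V\cap V'$ lie in the stratum of $Q$. After translation by elements of $\Gamma$, both sections are given near $y$ by $Q$-adapted sections. The actions of $N_Q$ and $A_Q$ commute with right translation by $K$, so the transition function is invariant under both groups. It is therefore a smooth function of the coordinate in $D_Q$, which extends continuously to a neighborhood of $y$.
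\end{proof}

Products of a bump function of $z$ and of smooth step functions of the $\log a^\alpha$ are continuous on $\widehat X$, may be chosen with support in $V$, and have bounded differential on $X$. As $\widehat X$ is compact, each open covering admits a partition of unity with bounded differentials. In particular the sheaves $\mathcal L^\bullet(E)$ are fine.

\subsection{A classifying map}

Let $\mathcal V$ be the Hermitian bundle on $X$ attached to a unitary representation of $K$, and let $\nabla$ be its invariant connection.

\begin{lemma}\label{lem:classifying}
There is an isometric embedding $\iota:\mathcal V\to X\times\CC^N$ with bounded covariant derivative, such that the associated map $\phi$ from $X$ to a Grassmannian $\Gr$ extends continuously to $\widehat X$. The differential of $\phi$ on $X$ is bounded.
\end{lemma}

\begin{proof}
Choose finitely many neighborhoods $V_i$ as in \eqref{eq:neighborhood}, and continuous functions $f_i$ with support in $V_i$, smooth on $X$ with bounded differentials, such that $\sum_if_i^2=1$. We regard $u_i:=u_{V_i}$ as a unitary frame of $\mathcal V$ and put
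$$
\iota(w)\;:=\;\big(f_i\cdot u_i^{-1}w\big)_i.
$$
This is isometric, and its covariant derivative is bounded by Lemma \ref{lem:frames}. The orthogonal projector onto its image is the block matrix
$$
\iota\iota^*\;=\;\big(f_if_j\cdot u_i^{-1}u_j\big)_{i,j}.
$$
It has bounded differential, and by the same lemma it extends continuously to $\widehat X$.
\end{proof}

\subsection{Rationality of the action}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
The $\QQ$-algebra $R$ is generated by Chern classes of representations of $K$, so we may assume that $\Omega_c$ is a Chern form of $(\mathcal V,\nabla)$. Let $\omega$ be the corresponding Chern form of the tautological bundle on $\Gr$. Then $\phi^*\omega$ is the Chern form of the connection $\nabla':=\iota^*\circ d\circ\iota$.

By Lemma \ref{lem:classifying} the difference $\nabla'-\nabla$ is bounded. So is the curvature of $\nabla'$, because it is pulled back along $\phi$, and so is the curvature of $\nabla$, because it is invariant. The Chern-Simons transgression $\eta$ is a universal polynomial in these three tensors. Hence $\eta$ is bounded, and so is
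$$
d\eta\;=\;\phi^*\omega-\Omega_c.
$$
Multiplication by a bounded form with bounded differential preserves $L^\bullet(U_\CC)$. Therefore $\Omega_c$ and $\phi^*\omega$ induce the same operator on the cohomology of this complex.

For the same reason $\mathcal L^\bullet(U_\CC)$ is a differential graded module over the inverse image $\phi^{-1}\Omega^\bullet_{\Gr}$ of the smooth de Rham complex. The latter is a resolution of the constant sheaf on $\widehat X$. Consequently multiplication by $\phi^*\omega$ induces on hypercohomology the cup product with
$$
\phi^*[\omega]\;\in\;H^\bullet(\widehat X,\QQ).
$$
The isomorphism in (W3) comes from a morphism of complexes of fine sheaves, so it respects this cup product. By (W2) the cup product preserves the $\QQ$-structure of $W^\mu H^\bullet(U_\CC)$.

Finally, multiplication by $\Omega_c$ preserves the harmonic forms as well as the space $B$ from the proof of Proposition \ref{prop:projection}. Thus it commutes with $h$, and it preserves the $\QQ$-structure of $\HH^\bullet(\Gamma,U_\CC)$.
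\end{proof}

\section{Cohomological representations as modules}

In this section we compute the $R$-modules $H^\bullet(\rho)$, and we show that those of distinct types are linearly independent.

\subsection{The Vogan-Zuckerman isomorphism}

Let $\rho\in\Pi(E)$. We recall the following facts from \cite[Theorems 5.3, 5.5 and 5.6]{vz}. As a $\lieg$-module, $\rho$ is isomorphic to some $A_\lieq(\lambda)$. Here $\lieq=\liel\oplus\lieu$ is the sum of the non-negative eigenspaces of an element $x\in\sqrt{-1}\cdot\mathrm{Lie}(K)$, and the $\lieu$-invariants of $E^\vee$ form a line $\CC e$ on which $\liel$ acts by $\lambda$. The $\liek$-type of highest weight $\lambda+2\rho(\lieu\cap\liep)$ occurs once, where $2\rho(\lieu\cap\liep)$ is the sum of the weights in $\lieu\cap\liep$. The highest weights of all other $\liek$-types arise from this one by adding weights of $\lieu\cap\liep$. With $r_\lieq:=\dim\lieu\cap\liep$ there is an isomorphism of graded vector spaces
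\begin{equation}
H^{\bullet+r_\lieq}(\rho)\;\cong\;\Hom_{\liel\cap\liek}\Big(\bigwedge\nolimits^\bullet(\liel\cap\liep),\CC\Big)\;=\;H^\bullet(Y_\liel,\CC).
\label{eq:vz}
\end{equation}
Here $Y_\liel=L_u/(L_u\cap K)$ is the compact dual symmetric space, $L_u$ being the compact form of the Levi subgroup. The homogeneous bundle $L_u\to Y_\liel$ gives a homomorphism $R\to H^\bullet(Y_\liel,\QQ)$.

\begin{proposition}\label{prop:vz}
The isomorphism \eqref{eq:vz} may be chosen $R$-linear.
\end{proposition}

\begin{proof}
Let $u$ span $\bigwedge^{r_\lieq}(\lieu\cap\liep)$. The largest eigenvalue of $x$ on $\bigwedge^\bullet\liep\otimes E^\vee$ is the value of $\lambda+2\rho(\lieu\cap\liep)$ at $x$, and its eigenspace is
\begin{equation}
\Big(u\wedge\bigwedge\nolimits^\bullet(\liel\cap\liep)\Big)\otimes e.
\label{eq:eigenspace}
\end{equation}
Hence each $\omega\in H^\bullet(\rho)$ takes values in the lowest $\liek$-type. In this $\liek$-type the same eigenvalue belongs to the line spanned by a highest weight vector $w$, because the highest weight is a character of $\liel\cap\liek$. We may therefore define an $(\liel\cap\liek)$-invariant form $\omega^\flat$ by
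$$
\omega\big((u\wedge\xi)\otimes e\big)\;=\;\omega^\flat(\xi)\cdot w.
$$
A non-zero $\omega$ has $w$ in its image and so does not vanish on \eqref{eq:eigenspace}. Thus $\omega\mapsto\omega^\flat$ is injective, and it is bijective by \eqref{eq:vz}.

The form $\Omega_c$ is invariant under $x$. It therefore vanishes on any product of vectors from $\lieq\cap\liep$ of which at least one lies in $\lieu$. Expanding the exterior product we find
$$
(\Omega_c\wedge\omega)^\flat\;=\;\Omega_c|_{\liel\cap\liep}\wedge\omega^\flat.
$$
The restriction of $\Omega_c$ to $\liel\cap\liep$ is the Chern-Weil form of $c$ on $Y_\liel$, since in both cases the curvature is given by the Lie bracket.
\end{proof}

\subsection{Products of Grassmannians}

Let $\Lambda=\QQ[h_1,h_2,\dots]$ be the ring of symmetric functions, with power sums $\mathsf p_k$ and Schur functions $s_\kappa$. The Schur functions are orthonormal for the Hall inner product, and the coproduct is adjoint to the product (cf.\ \cite[Chapter I]{macdonald}). We set
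$$
A\;:=\;\bigotimes_{v\in\mathcal U}\Lambda,
$$
and write $f^{(v)}$ for the copy of $f\in\Lambda$ in the factor $v$.

For $v\in\mathcal U$ let $x_{v,1},\dots,x_{v,p_v+q_v}$ be the weights of the dual of the standard representation of $\su(p_v,q_v)$. The rational cohomology of $BK$ is the ring of Weyl invariant polynomials in the rational weights of $K$. So we have a homomorphism
\begin{equation}
A\;\to\;R,\qquad f^{(v)}\;\mapsto\;f(x_{v,1},\dots,x_{v,p_v}),
\label{eq:AtoR}
\end{equation}
which doubles degrees.

A {\em type} is a family $T=(T_v)_{v\in\mathcal U}$ of finite multisets of pairs of positive integers. Let $\Gr(a,b)$ be the Grassmannian of $a$-planes in $\CC^{a+b}$, with tautological subbundle $S$ and quotient bundle $Q$. We put
$$
Y_T\;:=\;\prod_{v\in\mathcal U}\;\prod_{(a,b)\in T_v}\Gr(a,b),\qquad M_T\;:=\;H^\bullet(Y_T,\CC),\qquad d_T\;:=\;\dim_\CC Y_T.
$$
We let $f^{(v)}$ act on $M_T$ through its value on the Chern roots of the sum of the bundles $S^\vee$ on the factors belonging to $v$. Let $I_T$ be the kernel of $A\to M_T$. It is a homogeneous ideal, and it is the annihilator of $M_T$.

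Suppose that $\lieq$ has type $T$, in the sense that for each $v\in\mathcal U$ the non-compact blocks in \eqref{eq:levi} are listed by $T_v$. Then $Y_\liel$ is the product of $Y_T$ and of the compact duals coming from the factors $v\notin\mathcal U$. The homogeneous bundle attached to $\CC^{p_v}$ is the sum of the bundles $S$ at $v$ and of a trivial bundle. Proposition \ref{prop:vz} gives an isomorphism of graded $A$-modules
\begin{equation}
H^\bullet(\rho)\;\cong\;M_T\otimes V_\rho,
\label{eq:module}
\end{equation}
where $V_\rho$ is a non-zero graded vector space and $A$ acts on the first factor only. If all non-compact factors belong to $\mathcal U$, then $V_\rho$ is a line in degree $\dim_\CC D-d_T$.

\subsection{Recovering the type}

We write $s_{a,b}$ for the Schur function of the rectangle with $a$ rows and $b$ columns. The next lemma is known, cf.\ \cite{rajan} for unique factorization of characters in general. We include a short proof.

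\begin{lemma}\label{lem:irreducible}
For $a,b\geq1$ the polynomial $s_{a,b}$ is irreducible in $\Lambda$.
\end{lemma}

\begin{proof}
The standard involution of $\Lambda$ interchanges $s_{a,b}$ and $s_{b,a}$, so we may assume $a\leq b$. We use induction on $a$, starting from $s_{1,b}=h_b$. For $a\geq2$ the variable $h_{a+b-1}$ occurs exactly once in the Jacobi-Trudi determinant
$$
s_{a,b}\;=\;\det(h_{b-i+j})_{1\leq i,j\leq a},
$$
and its cofactor is $\pm s_{a-1,b-1}$. In a non-trivial factorization of $s_{a,b}$, one factor is free of $h_{a+b-1}$ and divides this cofactor. By induction it then follows that $s_{a-1,b-1}$ divides $s_{a,b}$.

Now specialize $h_b$ to $1$ and all other $h_k$, $k\geq1$, to $0$. The matrix for $s_{a,b}$ becomes triangular with ones on the diagonal. The last row of the matrix for $s_{a-1,b-1}$ is $(h_{b-a+1},\dots,h_{b-1})$ and becomes zero. This contradicts the divisibility.
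\end{proof}

\begin{proposition}\label{prop:annihilator}
The ideal $I_T$ determines $T$.
\end{proposition}

\begin{proof}
By Schubert calculus the integral of $s_\kappa(S^\vee)$ over $\Gr(a,b)$ is $1$ if $s_\kappa=s_{a,b}$, and $0$ otherwise. Evaluation of a symmetric function on a direct sum of bundles is given by the coproduct. Hence for all $f\in A$,
$$
\int_{Y_T}f\;=\;\langle f,F_T\rangle,\qquad F_T\;:=\;\prod_{v\in\mathcal U}\;\prod_{(a,b)\in T_v}s_{a,b}^{(v)}.
$$
It follows that $I_T$ contains all homogeneous elements of degree greater than $d_T$, and that its part of degree $d_T$ is the hyperplane orthogonal to $F_T$. So $I_T$ determines $d_T$ and the line $\QQ F_T$. By Lemma \ref{lem:irreducible} the $s^{(v)}_{a,b}$ are irreducible in the polynomial ring $A$, and no two of them are proportional. Unique factorization concludes the proof.
\end{proof}

In view of \eqref{eq:module} this also shows that the type $T(\rho)$ of $\rho$ is independent of the choice of $\lieq$.

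\subsection{Linear independence}

For a finite-dimensional graded complex vector space $M$ with a graded action of $A$, and for a homogeneous ideal $I\subseteq A$, we define
$$
P_I(M)\;:=\;P\big(\{y\in M\mid Iy=0\}\big).
$$
This polynomial is additive in direct sums. It does not change under semilinear bijections which preserve degrees and commute with $A$.

\begin{proposition}\label{prop:independence}
Let $c_T\in\QQ[t]$ be polynomials, almost all zero, such that
$$
\sum_Tc_T\cdot P_I(M_T)\;=\;0
$$
for every homogeneous ideal $I\subseteq A$. Then all $c_T$ vanish.
\end{proposition}

\begin{proof}
Suppose not. After dividing by a power of $t$ we may assume that the set $\mathcal T$ of types with $c_T(0)\neq0$ is non-empty. The constant term of $P_I(M_T)$ is $1$ if $I\subseteq I_T$, and $0$ otherwise. Choose $T_0\in\mathcal T$ such that $I_{T_0}$ is maximal among the $I_T$, $T\in\mathcal T$, and take $I=I_{T_0}$. By Proposition \ref{prop:annihilator} the constant term of the sum is $c_{T_0}(0)$, which is not zero.
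\end{proof}

For instance the two sides of \eqref{eq:intro} are separated by $\mathsf p_2$, which is zero on ${\bf P}^1\times{\bf P}^1$ and non-zero on ${\bf P}^2$.

\section{Galois conjugation of the discrete spectrum}

In this section we combine the preceding results.

\subsection{Passage to the adeles}

For a neat compact open subgroup $K_f\subseteq G(\Af)$ the space
\begin{equation}
G(\QQ)^0\backslash\big(D\times G(\Af)/K_f\big)
\label{eq:adelic}
\end{equation}
is a finite union of quotients $\Gamma\backslash D$. Let $\HH^\bullet(G,E)$ be the direct limit of the spaces of square integrable harmonic forms on \eqref{eq:adelic}. By real approximation and \cite{borelgarland} it is a semisimple admissible $G(\Af)$-module, and for irreducible $\pi_f$ we have
\begin{equation}
\HH^\bullet(\pi_f,E)\;:=\;\Hom_{G(\Af)}\big(\pi_f,\HH^\bullet(G,E)\big)\;=\;\bigoplus_{\rho\in\Pi(E)}H^\bullet(\rho)^{\oplus m(\rho\otimes\pi_f)}
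\label{eq:isotypic}
\end{equation}
as graded $R$-modules.

On connected components the group $G(\Af)$ acts through pullbacks along coverings as in (W2). So the maps \eqref{eq:sigma} assemble to a $G(\Af)$-equivariant map. With Theorem \ref{thm:rational} we obtain a $\sigma$-linear bijection
\begin{equation}
\HH^\bullet(\pi_f,E)\;\to\;\HH^\bullet({}^\sigma\pi_f,{}^\sigma E),
\label{eq:sigmaisotypic}
\end{equation}
which preserves degrees and commutes with $R$.

\subsection{Unitary factors}

We make no assumption on the factors $v\notin\mathcal U$ and set
$$
\mathcal P_T(\pi_f,E)\;:=\;\sum_{\rho\in\Pi(E),\;T(\rho)=T}m(\rho\otimes\pi_f)\cdot P\big(H^\bullet(\rho)\big).
$$
If $G$ is semisimple and $\Gamma\subseteq G(\QQ)^0$ is any arithmetic subgroup, we define $\mathcal P_T(\Gamma,E)$ in the same way, with $m(\rho,\Gamma)$ in place of $m(\rho\otimes\pi_f)$.

\begin{theorem}\label{thm:main}
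For each type $T$ and each $\sigma\in\Aut(\CC)$ we have
$$
\mathcal P_T({}^\sigma\pi_f,{}^\sigma E)\;=\;\mathcal P_T(\pi_f,E)
\qquad\text{and}\qquad
\mathcal P_T(\Gamma,{}^\sigma E)\;=\;\mathcal P_T(\Gamma,E).
$$
\end{theorem}

\begin{proof}
With the notation of \eqref{eq:module} put
$$
c_T\;:=\;\sum_{\rho\in\Pi(E),\;T(\rho)=T}m(\rho\otimes\pi_f)\cdot P(V_\rho),
$$
so that $\mathcal P_T(\pi_f,E)=c_T\cdot P(M_T)$. By \eqref{eq:isotypic} we have for each homogeneous ideal $I\subseteq A$,
\begin{equation}
P_I\big(\HH^\bullet(\pi_f,E)\big)\;=\;\sum_Tc_T\cdot P_I(M_T).
\label{eq:expansion}
\end{equation}
By \eqref{eq:sigmaisotypic} the left hand side is the same for $(\pi_f,E)$ and for $({}^\sigma\pi_f,{}^\sigma E)$. By Proposition \ref{prop:independence} the coefficients $c_T$ are the same as well. This proves the first identity.

For neat $\Gamma$ the second identity follows in the same way from \eqref{eq:matsushima} and Theorem \ref{thm:rational}. In general we choose a neat normal subgroup $\Gamma'\subseteq\Gamma$ of finite index, and apply the argument to the $\Gamma/\Gamma'$-invariants in $\HH^\bullet(\Gamma',E)$, which are respected by \eqref{eq:sigma}.
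\end{proof}

\begin{corollary}\label{cor:main}
Assume that all non-compact factors $\lieg_v$ belong to $\mathcal U$. Then
$$
m_T({}^\sigma\pi_f,{}^\sigma E)\;=\;m_T(\pi_f,E).
$$
If $\pi_f$ occurs in the cuspidal spectrum together with a discrete series representation in $\Pi(E)$, then ${}^\sigma\pi_f$ occurs in the cuspidal spectrum together with a discrete series representation in $\Pi({}^\sigma E)$, and the total multiplicities agree.
\end{corollary}

\begin{proof}
Each $V_\rho$ is a line, so the value of $\mathcal P_T(\pi_f,E)$ at $t=1$ is $m_T(\pi_f,E)\cdot\dim M_T$. The type is empty exactly when $\liel\subseteq\liek$, that is, when $\rho$ lies in the discrete series. By Wallach's theorem \cite{wallach}, an irreducible subrepresentation of the discrete spectrum which is tempered at infinity is cuspidal.
\end{proof}

\subsection{Other real forms}

Proposition \ref{prop:annihilator} has no analogue for $\mathfrak{sp}(8,\RR)$. There, on ${\bf P}^1\times{\bf P}^1$ as well as on ${\bf P}^2$, the image of $R$ is generated by the K\"ahler class, and \eqref{eq:intro} comes from an isomorphism of $R$-modules. Nevertheless some information survives.

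Let $\lieg_v$ be one of $\mathfrak{sp}(2n,\RR)$, $\mathfrak{so}^*(2n)$, $\mathfrak{sp}(p,q)$. For each $\rho$ we fix $\lieq$, and we let $h_v(\rho)$ be the largest Coxeter number of a non-compact simple factor of $\liel_v$, or $1$ if there is none. If $\HH^\bullet(\pi_f,E)\neq0$, we let $h_v(\pi_f,E)$ be the maximum of $h_v(\rho)$ over all $\rho\in\Pi(E)$ with $m(\rho\otimes\pi_f)\neq0$.

\begin{proposition}\label{prop:coxeter}
For each $\sigma\in\Aut(\CC)$ we have $|h_v({}^\sigma\pi_f,{}^\sigma E)-h_v(\pi_f,E)|\leq1$.
\end{proposition}

\begin{proof}
Let $z_k\in R$ be the $k$-th power sum of the weights of the standard representation of $\mathrm U(n)$ in the first two cases, and of $\mathrm{Sp}(p)$ in the third. Let $k(\rho)$ be the largest $k\geq1$ with $z_kH^\bullet(\rho)\neq0$, or $0$ if there is none. The algebra $\liel_v$ is a sum of blocks $\lieu(a,b)$ and of at most one block from the same family as $\lieg_v$. The image of $z_k$ in $H^\bullet(Y_\liel,\CC)$ is the sum of one class from each block, so it vanishes if and only if all these classes vanish.

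A non-compact block $\lieu(a,b)$ has Coxeter number $a+b$. It contributes $(1-(-1)^k)\mathsf p_k(S)$ in the first two cases, where the bundle is $S\oplus Q^\vee$, and $(1+(-1)^k)\mathsf p_k(S)$ in the third, where it is $S\oplus S^\vee$. Since $\mathsf p_k$ is the alternating sum of the hook Schur functions of size $k$, we have $\mathsf p_k(S)\neq0$ exactly for $k<a+b$.

For a block $\mathfrak{sp}(2m,\RR)$, of Coxeter number $2m$, the cohomology is generated by the Chern classes $c_1,\dots,c_m$ subject to $c(t)c(-t)=1$, and the square free monomials form a basis. Newton's identity
$$
\sum_{k\geq1}(-1)^{k-1}z_kt^{k-1}\;=\;c'(t)\,c(-t)
$$
gives $z_{2m-1}=\pm c_mc_{m-1}\neq0$ and $z_k=0$ for $k\geq2m$. For a block $\mathfrak{so}^*(2m)$, $m\geq2$, there is the additional relation $c_m=0$, and the same statements hold with $m-1$ in place of $m$. A non-compact block $\mathfrak{sp}(a,b)$ has Coxeter number $2(a+b)$. Its cohomology is that of $\Gr(a,b)$ in the squares of the weights, so the last non-zero class is $z_{2(a+b)-2}$.

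In all cases $k(\rho)+1\leq h_v(\rho)\leq k(\rho)+2$. The maximum of the $k(\rho)$ is the same on both sides of \eqref{eq:sigmaisotypic}, and the claim follows.
\end{proof}

\section{Arthur's Conjecture}

According to Arthur \cite{arthur}, a discrete automorphic representation should determine a homomorphism from $\mathrm{SL}(2)$ to the dual group which governs all its local components, cf.\ also \cite{clozel2007}. For an absolutely simple group of type $A_{n-1}$ over a number field this amounts to a partition of $n$. By Adams and Johnson \cite{adamsjohnson}, its parts should be the block sizes $a_i+b_i$ in \eqref{eq:levi} at every unitary place, for a suitable $\lieq$. We do not prove that such a common partition exists. In this section we establish, unconditionally, two relations between different places which are in accordance with it.

\subsection{Constraints on the weight}

Assume that $G^{\rm ad}$ is the restriction of scalars of an absolutely simple group of type $A_{n-1}$ over a number field $F$. The simple factors of $\lieg$ are numbered by the embeddings $\tau:F\to\CC$, and we regard $\mathcal U$ as a set of real embeddings. At $\tau$ the highest weight of $E$ is a sequence $\lambda_{\tau,1}\geq\cdots\geq\lambda_{\tau,n}$, defined up to a common shift. Let ${\bf n}_\tau(E)$ be the partition of $n$ given by the lengths of its maximal constant strings. It is not affected by duality or by the symmetry of the Dynkin diagram, and we have
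\begin{equation}
{\bf n}_{\sigma\circ\tau}({}^\sigma E)\;=\;{\bf n}_\tau(E).
\label{eq:permutedweights}
\end{equation}
We say that a multiset $T_v$ {\em fits into} a partition if its members $(a,b)$ can be distributed among the parts in such a way that the numbers $a+b$ assigned to a part add up to at most that part.

\begin{theorem}\label{thm:weights}
Let $\rho\in\Pi(E)$ occur in the discrete automorphic spectrum of $G$, or, for semisimple $G$, in the discrete spectrum of an arbitrary arithmetic subgroup of $G(\QQ)^0$. Then $T_v(\rho)$ fits into ${\bf n}_\tau(E)$ for every $v\in\mathcal U$ and every $\tau:F\to\CC$.
\end{theorem}

\begin{proof}
Choose $\sigma$ with $\sigma\circ\tau=v$. By Theorem \ref{thm:main} there is a $\rho'\in\Pi({}^\sigma E)$ of the same type as $\rho$. The highest weight of ${}^\sigma E^\vee$ is a character of the Levi factor of $\rho'$, so at $v$ it is constant on each block of \eqref{eq:levi}. Hence $T_v(\rho)$ fits into ${\bf n}_v({}^\sigma E)$, and this partition is ${\bf n}_\tau(E)$ by \eqref{eq:permutedweights}.
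\end{proof}

For $v\in\mathcal U$ let $\delta_v(E)$ be the maximum of $\sum ab$ over all multisets of pairs $(a,b)$ with $\sum a\leq p_v$ and $\sum b\leq q_v$ which fit into ${\bf n}_\tau(E)$ for all $\tau$.

\begin{corollary}\label{cor:vanishing}
Assume in addition that all non-compact factors belong to $\mathcal U$. Then for every neat arithmetic subgroup $\Gamma\subseteq G(\QQ)^0$,
$$
\HH^j(\Gamma,E)\;=\;0\qquad\text{whenever}\qquad|j-\dim_\CC D|\;>\;\sum_{v\in\mathcal U}\delta_v(E).
$$
\end{corollary}

\begin{proof}
We may replace $G$ by its derived group. By \eqref{eq:module} a representation of type $T$ only has cohomology in degrees $j$ with $|j-\dim_\CC D|\leq d_T$. By Theorem \ref{thm:weights} the types occurring in \eqref{eq:matsushima} satisfy $d_T\leq\sum_v\delta_v(E)$.
\end{proof}

As an example take $F$ real quadratic, the signature $(3,3)$ at both places, and the partitions $(3,3)$ and $(4,1,1)$. The local theory allows the degrees from $10$ to $26$, both for $E$ and for its conjugate. But the only collections of block sizes which fit into both partitions are $\emptyset$, $\{2\}$, $\{3\}$ and $\{2,2\}$. Hence $\delta_v(E)=2$ at both places, and the cohomology is confined to the degrees from $14$ to $22$.

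\subsection{Symmetry between the places}

Now let $G$ be part of a Shimura datum with reflex field $k$, and identify $D$ with a connected component of its symmetric domain. We assume that $G^{\rm ad}$ is anisotropic over $\QQ$, that all its simple factors are of type $A$, and that the stabilizer in $G(\RR)$ of a point of $D$ is connected. The last condition holds for adjoint groups and for groups of rational unitary similitudes. Then \eqref{eq:adelic} is the set of complex points of a smooth projective Shimura variety over $k$.

We normalize the isomorphisms $\lieg_v\cong\su(p_v,q_v)$ so that the Hodge cocharacter is dominant for the upper triangular matrices. This numbers the nodes of the Dynkin diagram of each $v\in\mathcal U$, and the special node is the $p_v$-th one. An element $\gamma\in\Aut(\CC/k)$ acts on the Dynkin diagram of $G$ and permutes the special nodes. It maps the component $v\in\mathcal U$ to a component $\gamma v\in\mathcal U$, and it either preserves or reverses the numbering. We define $\gamma T$ by
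$$
(\gamma T)_{\gamma v}\;:=\;T_v\qquad\text{or}\qquad(\gamma T)_{\gamma v}\;:=\;\{(b,a)\mid(a,b)\in T_v\}
$$
in these two cases respectively. Components with a single node are counted in the first case.

\begin{theorem}\label{thm:places}
For all $\pi_f$, $E$, $T$ and all $\gamma\in\Aut(\CC/k)$ we have
$$
m_{\gamma T}(\pi_f,E)\;=\;m_T(\pi_f,E).
$$
\end{theorem}

\begin{proof}
Fix a prime $\ell$ and an isomorphism $\overline{\QQ}_\ell\cong\CC$. Then $E$ defines a lisse $\ell$-adic sheaf on the tower of canonical models, and its geometric \'etale cohomology is $\HH^\bullet(G,E)$. So $\gamma$ acts $\CC$-linearly on $\HH^\bullet(G,E)$ and commutes with $G(\Af)$. In particular it acts on $\HH^\bullet(\pi_f,E)$.

The bundles attached to representations of $K$ underlie automorphic vector bundles, and the formation of automorphic vector bundles commutes with $\Aut(\CC/k)$, by \cite{harris} and \cite[Chapter III, Theorem 5.1]{milne}. Thus $\gamma$ transforms their Chern classes according to its action on weights through the Dynkin diagram, up to a power of the cyclotomic character which depends only on the degree.

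On weights, $\gamma$ sends $x_{v,i}$ to $x_{\gamma v,i}$ in the first case, and to $-x_{\gamma v,n+1-i}$ in the second, where $n=p_v+q_v$. For $j\geq1$ the class $\sum_{i=1}^nx_{\gamma v,i}^j$ acts as zero by Proposition \ref{prop:vz}, because it belongs to a trivial bundle on each $Y_\liel$. So the effect of $\gamma$ on the operators coming from \eqref{eq:AtoR} is described by the automorphism of $A$ given by
$$
\mathsf p_j^{(v)}\;\mapsto\;\mathsf p_j^{(\gamma v)}\qquad\text{or}\qquad\mathsf p_j^{(v)}\;\mapsto\;(-1)^{j-1}\mathsf p_j^{(\gamma v)}
$$
in the two cases. We denote it again by $\gamma$. The cyclotomic factors are irrelevant for homogeneous ideals, and we obtain
$$
P_{\gamma I}\big(\HH^\bullet(\pi_f,E)\big)\;=\;P_I\big(\HH^\bullet(\pi_f,E)\big).
$$

The duality isomorphism $\Gr(a,b)\cong\Gr(b,a)$ pulls $S^\vee$ back to $Q$, and $\mathsf p_j(Q)=(-1)^{j-1}\mathsf p_j(S^\vee)$. Hence $P_{\gamma I}(M_{\gamma T})=P_I(M_T)$. Inserting both identities into \eqref{eq:expansion} we get
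$$
\sum_T(c_{\gamma T}-c_T)\cdot P_I(M_T)\;=\;0
$$
for all $I$. Proposition \ref{prop:independence} gives $c_{\gamma T}=c_T$, and we have $c_T(1)=m_T(\pi_f,E)$.
\end{proof}

In particular, if $\Aut(\CC/k)$ acts transitively on $\mathcal U$, then each collection of non-compact block sizes which occurs with $\pi_f$ at one place in $\mathcal U$ also occurs with $\pi_f$ at every other place in $\mathcal U$.

\end{document}
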